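\documentclass[11pt, oneside]{amsart}
\usepackage{amssymb, amsmath, amsthm, enumerate, hyperref}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{thm}[lemma]{Theorem}
\newtheorem{prop}[lemma]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[lemma]{Definition}
\newtheorem{conv}[lemma]{Convention}

\newcommand{\HH}{\mathbb{H}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\calP}{\mathcal{P}}
\newcommand{\calQ}{\mathcal{Q}}
\newcommand{\Mod}{\mathrm{Mod}}
\newcommand{\Out}{\mathrm{Out}}

\begin{document}

\title{On hyperbolic planes and cobounded boundaries}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We extend the Bonk--Kleiner theorem on hyperbolic planes in hyperbolic groups to groups acting on hyperbolic spaces whose boundary need not be doubling, or even compact.

We deduce that a finitely presented, one-ended, properly relatively hyperbolic group with no parabolic splitting contains a quasi-isometrically embedded hyperbolic plane, whatever its peripheral subgroups are. For virtually abelian peripheral subgroups we determine exactly when a plane exists. We also show that the mapping class group of every surface of complexity at least two contains a stable plane and has path connected Morse boundary, and we prove similar results for the action of $\Out(F_n)$ on the free factor graph when $n\geq 18$.

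The main tool is a rule for pushing edges of a Cayley graph towards infinity. It produces self-similar continua at infinity all of whose points are cobounded.
\end{abstract}

\maketitle

\section{Introduction}

Bonk and Kleiner \cite{BK} proved that $\HH^2$ quasi-isometrically embeds in every one-ended hyperbolic group. They find a quasi-arc in the boundary, using that the boundary is doubling and linearly connected. For a group which merely acts on a hyperbolic space there are two further difficulties. The boundary is usually not doubling, and an arc in it need not be visible from the Cayley graph, because the rays towards the arc may spend a long time in cusps or in stabilizers.

Mackay and Sisto \cite{MS} overcame the second difficulty for groups hyperbolic relative to virtually nilpotent subgroups, which is exactly the case where the Bowditch boundary is doubling. The case of general peripheral subgroups is recorded as open in \cite[Remark 6.25]{St}. In this paper we deal with both difficulties at once, in a setting that also includes curve graphs and free factor graphs.

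Let the finitely generated group $G$ act on a hyperbolic space $X$. A \emph{$K$-ray} is a ray in the Cayley graph whose image in $X$ is a parametrized $K$-quasi-geodesic. We write $\partial_K\subseteq\partial X$ for the set of endpoints of $K$-rays starting at $1$, and we call $\partial_*=\bigcup_K\partial_K$ the \emph{cobounded boundary}. It is \emph{uniformly path connected} if for each $K$ there is $K'$ so that any two points of $\partial_K$ are joined by a path in $\partial_{K'}$. A \emph{plane over $X$} is a quasi-isometric embedding $\HH^2\to G$ which remains one when composed with the orbit map to $X$.

\begin{thm}\label{cocompact}
Suppose that the finitely generated group $G$ has an action of general type on a hyperbolic graph $X$, with finitely many orbits of edges and finitely generated vertex stabilizers. If $\partial X$ is connected and has no cut point, then:
\begin{enumerate}
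\item $\partial X$ is linearly connected;
\item $\partial_*$ is uniformly path connected;
\item if the action is acylindrical, or just non-uniformly acylindrical, then $G$ contains a plane over $X$.
\end{enumerate}
\end{thm}

The same method applies to the Bowditch space of a relatively hyperbolic group, where the action is not cocompact.

\begin{thm}\label{relhyp}
Let $G$ be a finitely generated group, hyperbolic relative to a finite collection of accessible proper subgroups. If $G$ is one-ended and does not split over a parabolic subgroup, then $\HH^2$ quasi-isometrically embeds in $G$.
\end{thm}

Accessibility is automatic if $G$ is finitely presented or virtually torsion-free. When the peripheral subgroups are one-ended, the plane can be chosen transversal to them (Proposition \ref{transversal}).

Mackay and Sisto also ask which groups hyperbolic relative to virtually nilpotent subgroups contain a plane \cite[Section 1]{MS}. We answer this in the virtually abelian case, which covers, for instance, all geometrically finite groups of isometries of $\HH^n$ and all $CAT(0)$ groups with isolated flats.

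\begin{thm}\label{abelian}
Let $G$ be a finitely generated group, hyperbolic relative to virtually abelian subgroups. Then $\HH^2$ quasi-isometrically embeds in $G$ if and only if $G$ is not the fundamental group of a finite graph of groups with finite edge groups and virtually abelian vertex groups.
\end{thm}

Our main tool is Theorem \ref{main}. Informally, it says the following.

\medskip
{\bf Pushing Lemma:} \emph{Suppose that the Cayley graph of $G$ stays connected at infinity after removing the preimage of any ball or horoball of $X$. Then each edge can be replaced by a path of bounded length lying further from the basepoint of $X$. Iterating gives paths in $\partial_*$. The rule can be given finite memory, and under a weak acylindricity assumption the resulting paths contain quasi-arcs.}
\medskip

The first step is modelled on the compactness argument of Bestvina and Mess \cite{BM}. We run it in the Cayley graph, which is locally finite, while measuring progress in $X$, which need not be. No estimate on how deep a ray goes into a cusp is then needed, since all points we ever use are group elements. For the last step we observe that, at each scale, two nearby pieces of our path have one of finitely many relative positions. So they either meet or are a definite distance apart, and this forces linear connectedness. This use of finite type is borrowed from the theory of self-similar sets, see \cite{BG}.

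The remaining applications concern mapping class groups and $\Out(F_n)$.

\begin{thm}\label{mcg}
Let $\Sigma$ be a connected orientable surface of genus $g$ with $p$ punctures, where $3g-3+p\geq2$. Then $\Mod(\Sigma)$ contains a plane over the curve graph, its cobounded boundary is uniformly path connected, and its Morse boundary is path connected.
\end{thm}

The bound is sharp, as in lower complexity $\Mod(\Sigma)$ is virtually free. Planes over curve graphs were first constructed, for suitable surfaces, by Leininger and Schleimer \cite{LS}. Chaika and Hensel proved that cobounded laminations form a path connected set for closed surfaces of genus at least $5$ and punctured surfaces of genus at least $2$ \cite{CH1}. They obtained the uniform statement and the one on Morse boundaries in large genus \cite{CH2}, where they also build a subshift of finite type with path connected limit set. The only topological input in our proof is Gabai's theorem \cite{Ga}. Theorem \ref{cocompact}(1) also shows that Wright's theorem on linear connectedness of the boundary of the curve graph \cite{Wr} follows from Gabai's.

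\begin{thm}\label{out}
For $n\geq18$, all three conclusions of Theorem \ref{cocompact} hold for the action of $\Out(F_n)$ on the free factor graph.
\end{thm}

The bound on $n$ is used only to know that the boundary is connected, which is due to Bestvina, Chaika and Hensel \cite{BCH}. We do not settle the cases $3\leq n\leq 17$. Nor do we settle Theorem \ref{relhyp} for inaccessible peripheral subgroups, or the analogue of Theorem \ref{abelian} for nilpotent ones, where the same statement is false \cite{MS}.

\section{Main definitions}

Let $X$ be a geodesic hyperbolic space with basepoint $o$. Gromov products are based at $o$ unless indicated, and $|x|=d(o,x)$. We fix $\delta\geq 1$ so that
$$(x|z)_w\geq\min\{(x|y)_w,(y|z)_w\}-\delta$$
for $w\in X$ and $x,y,z\in X\cup\partial X$. We also fix $\epsilon>0$ small enough that, for some $C$ and every finite chain in $X\cup\partial X$,
\begin{equation}\label{chain}
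e^{-\epsilon(u_0|u_k)}\leq C\sum_{i<k}e^{-\epsilon(u_i|u_{i+1})}.
\end{equation}
We give $\partial X$ a visual metric $\rho$ comparable to $e^{-\epsilon(\cdot|\cdot)}$. A metric space is \emph{linearly connected} if, for some $C$, any two points at distance $r$ lie in a continuum of diameter at most $Cr$.

An action of $G$ on $X$ is of \emph{general type} if there are loxodromic elements $a,b$ with disjoint pairs of fixed points. It is \emph{non-uniformly acylindrical} if for each $E$ there is $R$ so that, whenever $d(x,y)\geq R$, only finitely many elements move both $x$ and $y$ by at most $E$. Proper actions and acylindrical actions have this property.

\begin{conv}
$\Gamma$ is the Cayley graph of $G$ for a finite generating set $S$, and $d_S$ is its metric. When using $d$, $|\cdot|$ or Gromov products we write $g$ for $go$. Paths in $\Gamma$ may repeat a vertex. Constants in $O(1)$ depend only on the action and on the choices fixed so far.
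\end{conv}

A \emph{$K$-ray} is a path $(g_i)_{i\geq0}$ in $\Gamma$ with $d(g_i,g_j)\geq|i-j|/K-K$ for all $i,j$. A ray is \emph{cobounded} if it is a $K$-ray for some $K$. The endpoint of any cobounded ray lies in $\partial_*$.

\begin{defn}
A \emph{horofunction} is a function $h:G\to\R$ which is a pointwise limit of functions $d(r_k,\cdot)-d(r_k,1)$, where $r_k\in G$. The action satisfies (NS), for ``no separation'', if the following holds for every horofunction $h$ and every $t\in\R$. Any two cobounded rays along which $h\to+\infty$ eventually lie in the same component of the subgraph of $\Gamma$ spanned by $\{h\geq t\}$.
\end{defn}

Since $G$ is countable, every sequence $(r_k)$ has a subsequence defining a horofunction. Property (NS) is unaffected by rescaling $X$. It is also independent of $S$, because horofunctions are Lipschitz and $t$ is arbitrary.

\section{Pushing edges}

\begin{thm}\label{main}
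Suppose that the finitely generated group $G$ has an action of general type on a geodesic hyperbolic space $X$, and that (NS) holds. Then
\begin{enumerate}[(a)]
\item $\partial_*$ is uniformly path connected;
\item if the action is non-uniformly acylindrical, then $G$ contains a plane over $X$.
\end{enumerate}
\end{thm}

We prove (a) in this section and (b) in the next. We may assume that $a,b\in S$ and, after rescaling, that $d\leq d_S$.

\subsection{Pushing once}
Let $C_0=\delta+\sup_{i,j\geq0}(a^i|b^j)$, which is finite. By hyperbolicity, for all $x,r\in G$ there is $c\in\{a,b\}$ with $(r|xc^n)_x\leq C_0$ for all $n\geq0$. We choose $c$ as a function of $x^{-1}r$. Then
\begin{equation}\label{forward}
d(r,xc^n)\geq d(r,x)+|c^n|-2C_0\qquad(n\geq0).
\end{equation}
Set $T=2\delta+1$, and fix $N$ so that $|a^n|,|b^n|\geq T+2C_0+3$ for all $n\geq N$. The \emph{push} of $x$ away from $r$ is $P(x,r)=xc^N$. It satisfies $d(r,P(x,r))\geq d(r,x)+T$.

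\begin{lemma}\label{push}
There is $L\geq 2$ with the following property. If $d_S(x,y)\leq1$ and $d_S(r,r')\leq1$, then there is a path $z_0,\dots,z_k$ in $\Gamma$ from $P(x,r)$ to $P(y,r')$, with $2\leq k\leq L$, such that $d(r,z_j)\geq d(r,x)+T$ for all $j$.
\end{lemma}

\begin{proof}
We may take $x=1$. Suppose that $(y_l,r_l,r'_l)$ is a counterexample for $L=l$. After passing to a subsequence, $y_l=y$ is constant, the pushes are $c^N$ and $yc'^N$ for fixed $c,c'\in\{a,b\}$, and $h_l=d(r_l,\cdot)-d(r_l,1)$ converges to a horofunction $h$. By \eqref{forward},
$$h_l(c^n)\geq|c^n|-2C_0,\qquad h_l(yc'^n)\geq|c'^n|-2C_0-3.$$
So $h\to+\infty$ along the cobounded rays $(c^n)$ and $(yc'^n)$, and $h_l\geq T$ on both rays for $n\geq N$.

By (NS), for some $n\geq N$ there is a path from $c^n$ to $yc'^n$ on which $h\geq T+1$. This path is finite, so $h_l\geq T$ on it for all large $l$. Adding segments of the two rays gives a single path from $c^N$ to $yc'^N$ that works for all large $l$, a contradiction.
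\end{proof}

We fix such a path for each quadruple $(x,y,r,r')$, equivariantly. Set $L_1=N+L$, so that $d_S(x,z_j)\leq L_1$, and fix an integer $m>L_1+\delta$.

\subsection{Iterating with finite memory}
We would like to keep pushing away from $1$. To get self-similarity, we push each point away from its ancestor $m$ generations back instead.

A \emph{lineage} of generation $n$ is a sequence $v=(x_0,\dots,x_n)$ in $G$. Its \emph{anchors} are $A_i=1$ for $i<m$ and $A_i=x_{i-m}$ for $m\leq i\leq n$. It is \emph{admissible} if for all $i<n$
$$d_S(x_i,x_{i+1})\leq L_1\quad\text{and}\quad d(A_i,x_{i+1})\geq d(A_i,x_i)+T.$$
Infinite lineages are defined in the same way. If $v$ is admissible, so is $v^+=(x_0,\dots,x_n,P(x_n,A_n))$.

\begin{lemma}\label{progress}
An admissible lineage satisfies $|x_{i+1}|\geq|x_i|+1$. If it is infinite, then it converges to a point $\xi\in\partial_*$, and $(x_i|\xi)=|x_i|+O(1)$ for all $i$.
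\end{lemma}

\begin{proof}
The first claim is clear for $i<m$. Let $i\geq m$, and write $A=A_i$, $x=x_i$, $z=x_{i+1}$. By induction $|x|-|A|\geq m$, so $d(A,x)\geq m$ and $(1|A)_x\geq m$. Since $(A|z)_x\leq L_1<m-\delta$, hyperbolicity gives $(1|z)_x\leq(A|z)_x+\delta$. For any $u$ we have $d(u,z)-d(u,x)=d(x,z)-2(u|z)_x$. Hence $|z|-|x|\geq T-2\delta=1$.

It follows that $d(x_i,x_j)\geq|i-j|$, so joining consecutive entries by geodesics of $\Gamma$ gives a cobounded ray. Also $(x_j|x_{j+1})\geq|x_j|-L_1\geq |x_i|+(j-i)-L_1$ for $j\geq i$. The last claim now follows from \eqref{chain}.
\end{proof}

A \emph{link} of generation $n$ is an ordered pair of admissible lineages $v=(x_0,\dots,x_n)$ and $w=(y_0,\dots,y_n)$ with $d_S(x_i,y_i)\leq1$ for all $i$. Its \emph{position} is $x_n$. The last anchors $r$ of $v$ and $r'$ of $w$ satisfy $d_S(r,r')\leq1$, so there is a chosen path $z_0,\dots,z_k$ for $(x_n,y_n,r,r')$. Put
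$$v_j=(x_0,\dots,x_n,z_j)\quad\text{for }0\leq j<k,\qquad v_k=w^+.$$
These lineages are admissible, and $v_0=v^+$. The pairs $(v_j,v_{j+1})$ are links of generation $n+1$, called the \emph{children} of $(v,w)$. Note that the first lineage of each child extends $v$.

For $x\in G$ let $\zeta(x)$ be the limit of the infinite lineage obtained from $(x)$ by repeating the operation $v\mapsto v^+$.

An edge $(x,y)$ of $\Gamma$ is a link of generation $0$. Assign to it the interval $[0,1]$, and inductively divide the interval of each link equally among its children, in order. A \emph{branch} is an infinite sequence of links starting with $(x,y)$, each a child of the previous one. A branch determines a point $s\in[0,1]$, and its positions form an infinite admissible lineage starting at $x$. Let $\gamma_{x,y}(s)$ be the limit of this lineage.

If two branches determine the same $s$, then their positions are eventually equal or adjacent, so $\gamma_{x,y}$ is well defined. Similarly, $\gamma_{x,y}(0)=\zeta(x)$ and $\gamma_{x,y}(1)=\zeta(y)$. The \emph{piece} of a link is the image of its interval. By Lemma \ref{progress}, if the link has generation $n$ and position $x_n$, then every point $\xi$ of its piece satisfies
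\begin{equation}\label{shadow}
(x_n|\xi)\geq|x_n|-O(1)\geq n-O(1).
\end{equation}
So $\gamma_{x,y}$ is a continuous path in $\partial_*$.

\begin{proof}[Proof of Theorem \ref{main}(a)]
Let $(g_n)$ be a $K$-ray from $1$ to $\xi$. By \eqref{shadow}, the paths $\gamma_{g_n,g_{n+1}}$ converge uniformly to $\xi$. So their concatenation extends to a path from $\zeta(1)$ to $\xi$.

Each point of $\gamma_{g_n,g_{n+1}}$ is the limit of an admissible lineage $(x_j)$ with $x_0=g_n$. For $i\leq n$ we have
$$d(g_i,x_j)\geq|x_j|-|g_i|\geq j+|g_n|-|g_i|\geq j+d(g_i,g_n)-C(K),$$
where the last step uses the Morse lemma. Hence following $g_0,\dots,g_n$ and then geodesics of $\Gamma$ through $x_1,x_2,\dots$ gives a $K'$-ray, where $K'\geq K$ depends only on $K$. So every point of $\partial_K$ is joined to $\zeta(1)$ in $\partial_{K'}$.
\end{proof}

\section{Finding planes}

We now assume that the action is non-uniformly acylindrical. By \eqref{shadow}, $\zeta(a^n)$ and $\zeta(b^n)$ have distinct limits. So there is an edge $(x,y)$ with $\zeta(x)\neq\zeta(y)$. Let $Z$ be the image of $\gamma_{x,y}$, a non-degenerate continuum.

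Let $t_0=|x|+mL_1+1$. For a branch $\lambda$ and $t\geq t_0$, consider the first link of $\lambda$ whose position has distance at least $t$ from $o$. Call its position $\lambda(t)$ and its piece $Z(\lambda,t)$. This link has generation at least $m$, and $t\leq|\lambda(t)|\leq t+L_1$. We will use three facts.

First, $Z(\lambda,t)$ has diameter $O(e^{-\epsilon t})$, by \eqref{shadow}.

Second, the sets $\lambda(t)^{-1}Z(\lambda,t)$ belong to a \emph{finite list} of continua. Indeed, the positions of all descendants of a link of generation at least $m$ depend only on the last $m+1$ entries of its two lineages, and they do so equivariantly. These entries lie at bounded word distance from the position of the link.

Third, if the branches $\lambda,\lambda'$ have limits $\xi,\xi'$, then Lemma \ref{progress} and hyperbolicity give
\begin{equation}\label{formula}
d(\lambda(t),\lambda'(s))=t+s-2\min\{t,s,(\xi|\xi')\}+O(1).
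\end{equation}

\begin{lemma}\label{finite}
There are $R$ and a finite set $\Phi\subseteq G$ so that $\lambda(t)^{-1}\lambda'(t)\in\Phi$ whenever $t\geq t_0$ and $(\xi|\xi')\geq t+R$.
\end{lemma}

\begin{proof}
By \eqref{formula} there is $E$ with $d(\lambda(s),\lambda'(s))\leq E$ for $t_0\leq s\leq(\xi|\xi')$. Let $R_0$ be the acylindricity constant for $2E$, and let $R=R_0+L_1$. The elements
$$u=\lambda(t)^{-1}\lambda(t+R),\qquad u'=\lambda'(t)^{-1}\lambda'(t+R)$$
have word length at most $L_1(R+1)$, so there are finitely many possibilities for them. Also $|u|\geq R_0$. The element $g=\lambda(t)^{-1}\lambda'(t)$ satisfies $d(1,g)\leq E$ and $d(u,gu')\leq E$. If $g_1$ satisfies the same inequalities, then $gg_1^{-1}$ moves both $o$ and $uo$ by at most $2E$. So each pair $(u,u')$ allows only finitely many $g$.
\end{proof}

\begin{lemma}\label{doubling}
$Z$ is linearly connected and doubling.
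\end{lemma}

\begin{proof}
As $Z$ is a continuum, it suffices to consider small scales. If $(\xi|\xi')\geq t+R$, then by Lemma \ref{finite} the pair of compact sets
$$\lambda(t)^{-1}Z(\lambda,t),\qquad\lambda(t)^{-1}Z(\lambda',t)$$
is one of finitely many. So there is $R_1\geq 0$ with the following property: whenever the two sets are disjoint, a point of the first and a point of the second have Gromov product at most $R_1$.

Given distinct $\xi,\xi'\in Z$, take $t=(\xi|\xi')-R-R_1-L_1-1$, and assume that $t\geq t_0$. Then
$$(\lambda(t)^{-1}\xi\,|\,\lambda(t)^{-1}\xi')\geq(\xi|\xi')-|\lambda(t)|>R_1.$$
Hence $Z(\lambda,t)$ and $Z(\lambda',t)$ meet. Their union is a continuum which contains $\xi,\xi'$ and has diameter $O(\rho(\xi,\xi'))$.

Now consider a ball of small radius $r$ around $\xi$. There is $t=-\epsilon^{-1}\log r+O(1)$ so that $(\xi|\xi')\geq t+R$ for all $\xi'$ in the ball. By Lemma \ref{finite} and the finite list, the ball is covered by boundedly many sets $Z(\lambda',t)$. Each of them is the union of at most $L^j$ pieces that are $j$ generations younger and have diameter $O(e^{-\epsilon(t+j)})$. For a suitable $j$ independent of $r$, these diameters are less than $r/2$.
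\end{proof}

\begin{lemma}\label{undistorted}
There is $C$ so that $d_S(\lambda(t),\lambda'(s))\leq Cd(\lambda(t),\lambda'(s))+C$ for all branches $\lambda,\lambda'$ and all $s,t\geq t_0$.
\end{lemma}

\begin{proof}
Let $\tau=\max\{t_0,\min\{t,s,(\xi|\xi')-R\}\}$. Then $d_S(\lambda(\tau),\lambda'(\tau))$ is bounded. This follows from Lemma \ref{finite} if $\tau>t_0$, and otherwise both points are at bounded word distance from $x$. Moreover $d_S(\lambda(t),\lambda(\tau))\leq L_1(t-\tau+1)$, and similarly for $\lambda'$. Now apply \eqref{formula}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}(b)]
From here we follow \cite{BK}. A complete, doubling, linearly connected metric space with more than one point contains an arc $J$ quasisymmetric to $[0,1]$, see \cite{Tu,Ma,TV}. By Lemma \ref{doubling} we may take $J\subseteq Z$.

The cone $\mathrm{Con}(M)$ over a bounded metric space $M$ is $M\times(0,\mathrm{diam}\,M]$ with the metric
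$$2\log\frac{d_M(z,z')+\max\{u,u'\}}{\sqrt{uu'}}.$$
A quasisymmetry between arcs is a power quasisymmetry \cite{TV}, so it induces a quasi-isometry $\mathrm{Con}([0,1])\to\mathrm{Con}(J)$ by \cite[Theorem 7.4]{BS}. For each $\xi\in J$ choose a branch $\lambda_\xi$ with limit $\xi$, and map
$$\mathrm{Con}(J)\ni(\xi,u)\mapsto\lambda_\xi\big(\max\{t_0,-\epsilon^{-1}\log u\}\big)\in G.$$
This is a quasi-isometric embedding for $d$ by \eqref{formula}. By Lemma \ref{undistorted} and $d\leq d_S$, it is also one for $d_S$.

Up to an additive error, $\mathrm{Con}([0,1])$ is the region $[0,1]\times(0,1]$ of the upper half-plane, which contains arbitrarily large hyperbolic balls. So we have maps from arbitrarily large balls of $\HH^2$ to $G$ that are uniform quasi-isometric embeddings for both $d$ and $d_S$. Translate them so that centers go to $1$, and restrict them to a fixed net of $\HH^2$. Since $\Gamma$ is locally finite, a subsequence converges pointwise. The limit gives a plane over $X$.
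\end{proof}

\section{Connected boundaries suffice}

In this section we derive (NS) from the topology of $\partial X$. We will use that every point $w$ on a geodesic $[z,z']$ satisfies $(w|z)\geq(z|z')$, and hence
\begin{equation}\label{convex}
(w|\xi)\geq\min\{(z|\xi),(z'|\xi)\}-2\delta\qquad(\xi\in\partial X).
\end{equation}
Fix a non-principal ultrafilter $\omega$. A horofunction defined by $(r_k)$ extends to $X$ as the $1$-Lipschitz function $h=\lim_\omega(d(r_k,\cdot)-|r_k|)$. The next proof uses the familiar fact that $h$ behaves like either a distance function or a Busemann function, compare \cite{MT}.

\begin{lemma}\label{inX}
Suppose that $\partial X$ is connected and has no cut point. Let $h$ be a horofunction and $t\in\R$. Then any two cobounded rays along which $h\to+\infty$ eventually lie in the same path component of $\{z\in X:h(z)\geq t\}$.
\end{lemma}

\begin{proof}
For $z\in X\cup\partial X$ let $\beta(z)=\lim_\omega(r_k|z)\in[0,\infty]$. Then $h(z)=|z|-2\beta(z)$ on $X$, and
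$$(z|w)\geq\min\{\beta(z),\beta(w)\}-\delta,\qquad\beta(w)\geq\min\{\beta(z),(z|w)\}-\delta.$$
By the first inequality, $\Omega=\{\xi\in\partial X:\beta(\xi)<\infty\}$ misses at most one point of $\partial X$. So $\Omega$ is connected.

Let $\xi\in\Omega$. If $z\in X$ and $(z|\xi)>\beta(\xi)+\delta$, then the second inequality gives $\beta(z)\leq\beta(\xi)+\delta$. Hence $h(z)\geq(z|\xi)-2\beta(\xi)-2\delta$. By \eqref{convex}, for large $R$ the set $\{z\in X:(z|\xi)\geq R\}$ lies in a single path component of $\{h\geq t\}$. This component is a locally constant function of $\xi\in\Omega$, so it is constant.

Finally, suppose that a cobounded ray $(g_n)$ ends at $\xi\notin\Omega$. Then $\beta(g_n)\geq(g_n|\xi)-\delta$, which is within bounded distance of $|g_n|$. So $h(g_n)\to-\infty$. Hence both given rays end in $\Omega$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{cocompact}]
Choose representatives $o=p_1,\dots,p_k$ of the orbits of vertices. For a vertex $p$ in the orbit of $p_i$, let $G(p)=\{g:gp_i=p\}$. This is a coset of a finitely generated group whose image in $X$ is uniformly close to $p$. So any two of its elements are joined by a path in $\Gamma$ whose image stays uniformly close to $p$. Since there are finitely many orbits of edges, $d_S(G(p),G(q))$ is uniformly bounded for adjacent $p,q$.

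Therefore every edge path in $X$ from $go$ to $g'o$ \emph{lifts} to a path in $\Gamma$ from $g$ to $g'$ whose image stays uniformly close to it. Together with Lemma \ref{inX}, this gives (NS). So (2) and (3) follow from Theorem \ref{main}.

For (1), let $(\xi|\eta)=t<\infty$. Choose vertices $z_n,z'_n$, for $n\geq0$, with $(z_n|\xi)\geq t+n$ and $(z'_n|\eta)\geq t+n$. Join the points $\dots,z'_1,z'_0,z_0,z_1,\dots$ by geodesics, and lift the result to a bi-infinite path $(g_i)$ in $\Gamma$. By \eqref{convex}, this path runs from $\eta$ to $\xi$ and satisfies $(g_i|\xi)\geq t-O(1)$. By \eqref{shadow}, the concatenation of the paths $\gamma_{g_i,g_{i+1}}$ extends to a path from $\eta$ to $\xi$ of diameter $O(e^{-\epsilon t})$.
\end{proof}

Cut points can sometimes be excluded algebraically. The next lemma is a topological version of the Helly argument for fixed points in trees, as used in \cite{Br}.

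\begin{lemma}\label{cut}
Suppose that $G$ is generated by finite subgroups $B_1,\dots,B_k$, any two of which generate a finite subgroup. Let $G$ act by homeomorphisms on a connected metric space $M$, so that for all non-empty open sets $U,V$ there is $g\in G$ with $g(M\setminus U)\subseteq V$. Then $M$ has no cut point.
\end{lemma}

\begin{proof}
If $M\setminus\{\eta\}$ is the disjoint union of non-empty open sets $U,V$, call them \emph{opposite sides} at $\eta$. The sets $U\cup\{\eta\}$ and $V\cup\{\eta\}$ are then connected. If $F$ is a finite subgroup not fixing $\eta$, call a side at $\eta$ \emph{$F$-small} if it is disjoint from $F\eta$.

{\bf Claim 1:} Exactly one of two opposite sides is $F$-small.

At most one is. If neither is, then every point of $F\eta$ has two opposite sides that both meet $F\eta$. Among all such sides choose one, say $U$ at $\eta_1$, containing the fewest points of $F\eta$. Pick $\eta_2\in U\cap F\eta$, and let $U'$ be such a side at $\eta_2$ that does not contain $\eta_1$. By connectedness $U'\cup\{\eta_2\}\subseteq U$, which contradicts minimality.

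{\bf Claim 2:} An $F$-small side $U$ at $\eta$ contains no $F$-orbit.

Otherwise, pick $f\in F$ with $f\eta\neq\eta$. The connected set $U\cup\{\eta\}$ misses $f\eta$ and meets $fU$, so it lies in $fU$. Then $f^{-1}\eta\in U$, a contradiction.

Let $F_{ij}=\langle B_i,B_j\rangle$. The hypothesis on the action implies that $G$ fixes no cut point. So each cut point $\eta$ is moved by some $B_i$. If $B_i$ and $B_j$ both move $\eta$, then by Claim 1 the $B_i$-small, $F_{ij}$-small and $B_j$-small sides at $\eta$ are the same. Hence all groups $F_{ij}$ that move $\eta$ agree on which sides at $\eta$ are small. This notion of smallness is invariant under each $B_i$, since we may test it with a group $F_{ij}$ that moves $\eta$. So it is $G$-invariant.

Now let $U$ be a small side at a cut point $\eta$, and choose $g$ with $g(M\setminus U)\subseteq U$. Some $F=F_{ij}$ moves both $\eta$ and $g\eta$. As $gU$ is small, $Fg\eta\subseteq g(M\setminus U)\subseteq U$. This contradicts Claim 2.
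\end{proof}

\section{Applications}

\subsection{Relatively hyperbolic groups}
Let $G$ be finitely generated and hyperbolic relative to a finite collection $\calP$ of infinite proper subgroups. Choose $S$ so that $S\cap P$ generates $P$ for each $P\in\calP$. Let $X$ be the Bowditch space, that is, the graph obtained from $\Gamma$ by gluing a combinatorial horoball to each peripheral coset. It is hyperbolic and $G$ acts properly on it, see \cite{GM,Si}. We need two known facts.

\begin{enumerate}
\item[(F1)] If $u\neq v$ lie in a peripheral coset $Q$ with word metric $d_Q$, then $d(u,v)=2\log_2d_Q(u,v)+O(1)$, see \cite[Section 3]{GM}.
\item[(F2)] $\partial X$ is connected if and only if $G$ does not split relative to $\calP$ over a finite subgroup \cite{Bo12}. In that case all cut points are parabolic points, and there is a cut point if and only if $G$ splits relative to $\calP$ over a parabolic subgroup \cite{DH}.
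\end{enumerate}

Following \cite{MS}, a plane is \emph{transversal} if for each $M$ its intersections with the $M$-neighborhoods of peripheral cosets have uniformly bounded diameter.

\begin{prop}\label{transversal}
Suppose that $G$ is not virtually cyclic and that all members of $\calP$ are one-ended. The following are equivalent:
\begin{enumerate}
\item $G$ does not split relative to $\calP$ over a finite or parabolic subgroup;
\item $\partial_*$ is uniformly path connected;
\item $\partial_*$ is connected.
\end{enumerate}
If they hold, then $G$ contains a transversal plane over $X$.
\end{prop}

\begin{proof}
The action is of general type, and $\partial_*$ is dense and contains no parabolic point. So (3) implies (1) by (F2). Clearly (2) implies (3). Assuming (1), we will verify (NS). Theorem \ref{main} then gives (2) and a plane over $X$. This plane is transversal by (F1), because peripheral subgroups are undistorted \cite{DS}.

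By (F1) there is $A$ so that, for points of a peripheral coset $Q$,
\begin{equation}\label{double}
d_Q(u,v)\leq2d_Q(u',v')\ \Longrightarrow\ d(u,v)\leq d(u',v')+A.
\end{equation}
Fix a horofunction $h$ and $t\in\R$, and let $t'=t+A+2\delta$. By (F2) and Lemma \ref{inX}, two cobounded rays along which $h\to+\infty$ are eventually joined by an edge path in $X$ on which $h\geq t'$. Such a path consists of edges of $\Gamma$ and of excursions into horoballs. So it suffices to show that any two points of a peripheral coset $Q$ at which $h\geq t'$ are joined in the Cayley graph of $Q$ by a path avoiding
$$B=\{z\in Q:h(z)<t\}.$$

Let $x\in Q$ with $h(x)\geq t'$, and let $z,z'\in B$. Passing to the limit in the four-point inequality gives
$$h(x)+d(z,z')\leq\max\{h(z)+d(x,z'),\ h(z')+d(x,z)\}+2\delta.$$
So $\max\{d(x,z),d(x,z')\}>d(z,z')+A$. By \eqref{double},
\begin{equation}\label{far}
\max\{d_Q(x,z),d_Q(x,z')\}>2d_Q(z,z').
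\end{equation}
This implies $d_Q(z,z')<d_Q(x,z)$, so $B$ is finite. As $Q$ is infinite, its Cayley graph contains a bi-infinite geodesic through $x$. By \eqref{far}, this geodesic cannot meet $B$ on both sides of $x$. So $x$ lies in an infinite component of $Q\setminus B$. There is only one such component, because $Q$ is one-ended.
\end{proof}

\begin{proof}[Proof of Theorem \ref{relhyp}]
Each peripheral subgroup splits over finite groups with finite or one-ended vertex groups, and it is hyperbolic relative to the one-ended ones. So $G$ is hyperbolic relative to the collection of all these one-ended vertex groups \cite[Corollary 1.14]{DS}. Condition (1) of Proposition \ref{transversal} holds for this collection.
\end{proof}

\subsection{Virtually abelian peripheral subgroups}
Here parabolic splittings are allowed. The idea is that a plane can cross a flat along a strip between two parallel lines.

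\begin{proof}[Proof of Theorem \ref{abelian}]
Suppose first that $G$ splits as in the statement and that $\Psi:\HH^2\to G$ is a quasi-isometric embedding. Compose $\Psi$ with an orbit map to the Bass--Serre tree. The preimages of the two sides of an edge are separated in $\HH^2$ by a set of uniformly bounded diameter. So one of them is uniformly bounded, and $\Psi$ maps it uniformly close to the corresponding edge coset. Orient each edge away from this side. A given point of $\HH^2$ is on the bounded side of only finitely many edges, so the orientation has a sink. The image of $\Psi$ then lies in a bounded neighborhood of the vertex coset of the sink. This is impossible, as that coset has polynomial growth.

For the converse, note that $G$ is finitely presented, hence accessible. Passing to a vertex group of a splitting over finite groups, we may assume that $G$ is one-ended and not virtually abelian. Discarding the virtually cyclic members of $\calP$, we may assume that all members are one-ended.

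We use the maximal peripheral splitting \cite{Bo01}. The group $G$ acts on a bipartite tree $\mathcal T$ whose vertices are the parabolic points and the non-trivial cyclic elements of $\partial X$, with adjacency given by inclusion. Let $V$ be the stabilizer of a cyclic element $v$. It is relatively quasiconvex. It is hyperbolic relative to a set $\calQ$ of representatives of the stabilizers of the edges at $v$, and its Bowditch boundary is $v$, which is connected and has no cut point.

By (F2), $V$ does not split relative to $\calQ$ over a finite or parabolic subgroup. Subgroups of virtually abelian groups are undistorted, so $V$ is undistorted in $G$ \cite{Hr}. If all members of $\calQ$ are one-ended, we are done by Proposition \ref{transversal}. Otherwise let $C_1,\dots,C_k$ be the two-ended members, and let $D$ be the double of $V$ along them: the graph of groups has two vertices and $k$ edges. It suffices to prove the following two claims.

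{\bf Claim 1:} $\HH^2$ quasi-isometrically embeds in $D$.

By \cite{Da}, $D$ is hyperbolic relative to the one-ended members of $\calQ$ in the two copies of $V$. The group $V$ is one-ended relative to $C_1,\dots,C_k$. A graph of groups with two-ended edge groups is one-ended if each vertex group is one-ended relative to its incident edge groups \cite{To}. So $D$ is one-ended.

Let $D$ act on a tree $\mathcal T'$ with finite or parabolic edge stabilizers and with elliptic peripheral subgroups. The edge stabilizers of $\mathcal T'$ are elliptic in the Bass--Serre tree of the double. If some $C_i$ were not elliptic in $\mathcal T'$, then $D$ would split over a subgroup of infinite index in a conjugate of $C_i$, see \cite[Section 2.1]{GL}. That subgroup would be finite, which is impossible.

So all members of $\calQ$ are elliptic in $\mathcal T'$, and therefore every vertex group of the double fixes a point of $\mathcal T'$. No conjugate of $C_i$ fixes an edge of $\mathcal T'$, since $C_i$ is infinite and not parabolic in $D$. Hence all vertex groups fix the same point, and $D$ fixes it too. Proposition \ref{transversal} now applies to $D$.

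{\bf Claim 2:} $D$ quasi-isometrically embeds in $G$.

Write $C_i=V\cap P_i$, where $P_i$ is the stabilizer of a parabolic point $p_i$ adjacent to $v$. As $C_i$ has infinite index in $P_i$, we can choose $z_i\in P_i\setminus C_i$ with finite conjugacy class in $P_i$. Then $d_S(c,z_ic)$ is bounded for $c\in C_i$.

Model $D$ by a tree of copies of a Cayley graph of $V$. In each copy, each coset of each $C_i$ is joined by rungs to a coset in a neighboring copy. Map one copy to $V$ by the identity, and proceed outwards. Suppose that a copy is mapped by $u\mapsto gu$, and that a new neighbor is attached along $u_0C_i$. Choose coordinates on the neighbor so that the rungs join $u_0c$ to $c$, and map the neighbor by $u\mapsto gu_0z_iu$. The resulting map is Lipschitz. It sends the corresponding edge of the Bass--Serre tree to the path $gv,\ gu_0p_i,\ gu_0z_iv$ in $\mathcal T$. Since $z_iv\neq v$, and distinct cosets in a copy give distinct parabolic points, this map of trees is locally injective and hence injective.

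Now take two points lying in copies at distance $j$ in the tree, whose images in $G$ are at distance $\ell$. Then $j=O(\ell)$, because the orbit map to $\mathcal T$ is Lipschitz. A geodesic of $\Gamma$ between the images passes, in order, uniformly close to the $j$ edge cosets $gu_0C_i$ that separate them. The endpoints of each of the resulting $j+1$ subpaths are uniformly close to the image of a single copy of $V$. As $V$ is undistorted, the original points are joined in the model of $D$ by a path of length $O(\ell+j+1)$.
\end{proof}

\subsection{Mapping class groups}

\begin{proof}[Proof of Theorem \ref{mcg}]
The curve graph is hyperbolic \cite{MM}. The action of $\Mod(\Sigma)$ is of general type and acylindrical \cite{Bo08}, and it has finitely many orbits of edges and finitely generated vertex stabilizers. The boundary is the space of ending laminations \cite{Kl}. By \cite{Ga}, any two points of this space lie on a simple closed curve. So it is connected and has no cut point, and Theorem \ref{cocompact} applies.

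By \cite{DuT,ABD}, Morse geodesic rays in $\Mod(\Sigma)$ are $K$-rays, and $K$-rays are Hausdorff close to Morse geodesic rays, quantitatively. Each stratum of the Morse boundary is compact \cite{Co} and maps continuously to the boundary of the curve graph. This map is injective, because the argument of Lemma \ref{finite} shows that cobounded rays with the same endpoint are at finite Hausdorff distance in $\Gamma$. So it is a homeomorphism onto its image. Hence every path in $\partial_{K'}$ lifts to a path in a stratum, and the Morse boundary is path connected.
\end{proof}

\subsection{The free factor graph}
The free factor graph $\mathcal F$ of $F_n$, for $n\geq3$, is hyperbolic \cite{BF}. The action of $\Out(F_n)$ on it is of general type, with finitely many orbits of edges and finitely generated vertex stabilizers. The next lemma is a consequence of the contraction property proved by Bestvina and Feighn.

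\begin{lemma}\label{wpd}
The action of $\Out(F_n)$ on $\mathcal F$ is non-uniformly acylindrical.
\end{lemma}

\begin{proof}
Let $d_{CV}$ be the Lipschitz metric on Outer space, and let $\pi$ be the projection to $\mathcal F$. Any two vertices of $\mathcal F$ are uniformly close to the projections of the endpoints of a compact folding path, and folding paths project to uniform unparametrized quasi-geodesics \cite{BF}. By \cite[Proposition 7.2]{BF} and \cite[Lemma 4.2]{DoT}, there is $B$ with the following property. If $\sigma$ is a folding path and $d_{CV}(H,\sigma(t))\geq d_{CV}(H,H')$ for all $t$, then the closest point projections of $\pi(H)$ and $\pi(H')$ to $\pi(\sigma)$ are within distance $B$ of each other.

Fix $E$, and let $x,y\in\mathcal F$ be far apart in terms of $E$. Let $\sigma$ be a folding path from $H$ to $H'$, with $\pi(H)$ close to $x$ and $\pi(H')$ close to $y$. If $f$ moves $x$ and $y$ by at most $E$, then the projections of $\pi(fH)$ and $\pi(fH')$ to $\pi(\sigma)$ are more than $B$ apart. Hence $d_{CV}(fH,\sigma(t))<d_{CV}(H,H')$ for some $t$. Only finitely many $f$ satisfy this, because $\sigma$ is compact, $d_{CV}$ is comparable to its symmetrization on each thick part, and the action is proper for the symmetrized metric.
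\end{proof}

\begin{proof}[Proof of Theorem \ref{out}]
For $n\geq18$ the boundary $\partial\mathcal F$ is connected \cite{BCH}. For $n\geq 3$ the group $\mathrm{Aut}(F_n)$, and hence $\Out(F_n)$, is generated by three finite subgroups any two of which generate a finite subgroup \cite{Br}. The action on $\mathcal F$ is cobounded and of general type, so pairs of fixed points of loxodromic elements are dense in $\partial\mathcal F\times\partial\mathcal F$. By north-south dynamics, the hypothesis of Lemma \ref{cut} holds. So $\partial\mathcal F$ has no cut point, and we conclude by Theorem \ref{cocompact} and Lemma \ref{wpd}.
\end{proof}

\end{document}
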